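\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[round,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\RR{\mathbb R}
\def\TT{\mathbb T}\def\BB{\mathbb B}
\def\sA{\mathscr A}\def\sE{\mathscr E}\def\sG{\mathscr G}\def\sX{\mathscr X}
\def\bo{\mathbf o}\def\be{\mathbf e}\def\bu{\mathbf u}\def\one{\mathbf 1}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{On the Limiting Distribution of the Largest Singular Value of a Random Tensor with Heavy Tailed Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the limiting distribution of the largest singular value, or spectral norm, of a $d\times\cdots\times d$ random tensor of order $p\ge3$ with iid entries of mean zero and unit variance. For Gaussian entries we show that the norm, which is of order $\sqrt d$, fluctuates on the scale $1/\sqrt d$ and follows the Gumbel law. We then show that the same limit, with the same centering and scale, holds for a general entry $E$ if and only if $t^{2p}\PP(|E|>t)\to0$. No symmetry, density or further moment matching is required. These results are the tensor counterparts of the Tracy--Widom law and of the Lee--Yin criterion for its universality. They yield a test for a rank-one spike, based on the tensor SVD, whose asymptotic level is exact under heavy tailed noise.
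\end{abstract}

\section{Introduction}

Deciding whether a data matrix carries a low rank signal usually comes down to comparing its largest singular value with that of pure noise. For matrices this benchmark is well understood. Under Gaussian noise it has Tracy--Widom fluctuations \citep{J01}. For other noise distributions the same limit holds precisely when the entries satisfy $t^4\PP(|E|>t)\to0$. See \cite{LY14} for symmetric matrices and \cite{DY18} for singular values. Our purpose is to prove the corresponding theorems for tensors.

The setting is the spiked model
\begin{equation}\label{eq:model}
\sX=\lambda\,\bu_1\otimes\cdots\otimes\bu_p+\sE ,
\end{equation}
where $p\ge3$ is fixed, the $\bu_k$ are unit vectors in $\RR^d$, and the entries of $\sE$ are independent copies of a random variable $E$ with mean zero and variance one. For a tensor $\sA$ and $x=(x_1,\dots,x_p)$ write $\sA(x)=\langle\sA,x_1\otimes\cdots\otimes x_p\rangle$. The tensor SVD maximizes $\sX(x)$ over $\TT=(\mathbb S^{d-1})^p$, and the maximum $\|\sX\|$ is the largest singular value. \cite{AY21} related the performance of the tensor SVD under heavy tails to $\|\sE\|$, and bounded this norm in terms of the moments of $E$.

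The size of the norm has since received much attention. Bounds without multiplicative logarithmic losses are given by \cite{B24}, \cite{LP26}, \cite{LL26} and \cite{DW26}. For Gaussian entries, the limit of $\|\sE\|/\sqrt d$ follows from \cite{DM24} and \cite{BS25}. More is known for the related quantity $\max_{|v|=1}\langle\sE,v^{\otimes p}\rangle$, the ground state energy of the spherical $p$-spin model. Building on \cite{ABC13} and \cite{S17}, \cite{SZ17} proved that it has Gumbel fluctuations when the entries are Gaussian. \cite{SS24} showed that its leading order is universal when $E$ has $2p$ moments; see also \cite{K26}. To our knowledge, the fluctuations of $\|\sE\|$ were unknown even for Gaussian entries, and in neither problem had universality been established on the scale of the fluctuations. That scale is smaller than the leading order by a factor of $d$.

We settle both questions for $\|\sE\|$. We give a constant $\theta_p$ and a centering sequence $m_d$, neither depending on the distribution of $E$, such that
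$$
\PP\left\{\theta_p\sqrt d\,(\|\sE\|-m_d)\le s\right\}\to\exp(-e^{-s})\qquad\text{for all }s\in\RR
$$
if and only if
\begin{equation}\label{eq:tail}
\lim_{t\to\infty}t^{2p}\,\PP(|E|>t)=0 .
\end{equation}
Condition \eqref{eq:tail} says exactly that the largest entry of $\sE$ is $o_p(\sqrt d)$. Thus a single huge entry is the only way in which heavy tails can affect the limit law. For $p=2$ the condition is that of Lee and Yin.

Resolvents and traces, on which the matrix results rest, are not available here. We work instead with the critical points of $x\mapsto\sE(x)$. In the Gaussian case, the Kac--Rice formula leads to a differential equation for the distribution function of the norm. The main input is an estimate for pairs of critical points, which extends to $p$ overlaps an inequality of \cite{S17} for one overlap. In the general case, we first show that the highest critical points are delocalized, nondegenerate and not too numerous. For this we split a vector into its large and small coordinates, as did \cite{SS24}, and use a one-sided form of the Lindeberg argument for maxima \citep{C05}. We then apply a second Lindeberg argument to a smooth function of the critical values, in the spirit of the treatment of eigenvalues by \cite{TV10}.

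Section 2 states the Gaussian limit, and Section 3 the universality theorem and its use in testing. Section 4 collects some remarks, and Section 5 contains the proofs.

\section{Largest Singular Value of Gaussian Tensors}

Let $\sG$ denote a tensor with independent standard normal entries. Let $\omega_p$ be the unique root in $(\sqrt{p-1},\infty)$ of
$$
p\log\omega^2=\omega^2+p-2-(p-1)/\omega^2,
$$
and put
$$
a_p=\omega_p+(p-1)/\omega_p,\qquad \theta_p=\omega_p-1/\omega_p .
$$
For example, $a_3\approx2.870$ and $\theta_3\approx1.083$.

To define the centering, let $W$ be a symmetric matrix with $p\times p$ blocks of size $d-1$. Its diagonal blocks vanish, and its other entries are independent standard normal up to symmetry. With $\varphi$ the standard normal density, set
$$
P_d(u)=\EE\det(uI-W),\qquad
\Lambda_d(u)=2^{1-p}\left(\frac{|\mathbb S^{d-1}|}{(2\pi)^{(d-1)/2}}\right)^{p}\varphi(u)P_d(u).
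$$
The polynomial $P_d$ is explicit. Expanding the determinant over matchings gives $P_d(u)=\EE\prod_{k=1}^p(u+\mathrm iZ_0+Z_k)^{d-1}$ for independent standard normal $Z_0,\dots,Z_p$. Let $m_d$ be the largest solution of $\Lambda_d(u)=\theta_p\sqrt d$, which exists for large $d$, and write
$$
u(s)=m_d+\frac{s}{\theta_p\sqrt d}.
$$

\begin{theorem}\label{th:gauss}
Let $p\ge3$. As $d\to\infty$, $m_d/\sqrt d\to a_p$, and $\PP\{\|\sG\|\le u(s)\}\to\exp(-e^{-s})$ for every $s\in\RR$.
\end{theorem}

The integral $\int_u^\infty\Lambda_d$ is the tube approximation of \cite{KT01} to $\PP(\|\sG\|>u)$, derived there for fixed $d$ and $u\to\infty$. Our proof shows that this integral tends to $e^{-s}$ at $u=u(s)$. In high dimensions, therefore, $\exp(-\int_u^\infty\Lambda_d)$ approximates the bulk of the distribution as well.

\section{Universality under Heavy Tailed Noise}

\subsection{A Necessary and Sufficient Condition}

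The following is our main result.

\begin{theorem}\label{th:main}
Let $p\ge3$, and let the entries of $\sE\in\RR^{d\times\cdots\times d}$ be independent copies of a random variable $E$ with mean zero and variance one. The following are equivalent.
\begin{enumerate}
\item[(i)] $t^{2p}\PP(|E|>t)\to0$ as $t\to\infty$.
\item[(ii)] $\|\sE\|/\sqrt d\to a_p$ in probability.
\item[(iii)] $\PP\{\theta_p\sqrt d(\|\sE\|-m_d)\le s\}\to\exp(-e^{-s})$ for every $s\in\RR$.
\end{enumerate}
\end{theorem}

For third order tensors, a finite sixth moment is thus enough. The entries may be discrete or skewed, and the centering needs no correction for skewness or kurtosis.

The lower bound stated in Theorem 2.1 of \cite{AY21} would place the critical moment at $4(p-1)$. Since $2p<4(p-1)$, that lower bound is incompatible with Theorem \ref{th:main} for moments strictly between the two values. Their upper bounds are not affected, and we use neither.

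\subsection{Testing for a Spike}

Theorem \ref{th:main} calibrates the tensor SVD without knowledge of the noise distribution.

\begin{corollary}\label{co:test}
Assume \eqref{eq:model} and \eqref{eq:tail}, and let $0<\alpha<1$. The test that rejects $\lambda=0$ when $\|\sX\|>u(-\log\log\frac1{1-\alpha})$ has asymptotic level exactly $\alpha$. Its power tends to one whenever $\lambda-m_d\to\infty$.
\end{corollary}

The level is unchanged if the noise level is estimated by $d^{-p/2}\|\sX\|_{\rm HS}$. Under the null hypothesis this estimate is $1+O_p(d^{-p/2})$, so dividing by it changes the statistic by $O_p(1/d)$.

\section{Concluding Remarks}

We have identified the limit law of the largest singular value of a random tensor, and exactly the class of entries for which it holds. The tail condition continues the matrix case, but the law does not. For $p\ge3$ we have $a_p>2\sqrt{p-1}$, so the maximum is attained at one of many isolated local maxima, and extreme value statistics replace Tracy--Widom statistics.

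Several questions remain. We give no rate of convergence. For $p=3$ the gap $a_3-2\sqrt2$ is only about $0.04$, so the convergence may be slow. We also do not treat unequal dimensions, or the distribution of $\|\sX\|$ when $\lambda$ is of order $\sqrt d$.

\section{Proofs}

Throughout, $d$ is large, and $c,C$ are positive constants that do not depend on $d$. We write $|\cdot|$ for the Euclidean norm and $\BB$ for the product of $p$ unit balls. For $I=(i_1,\dots,i_p)$ we put $x^I=\prod_kx_{ki_k}$. Gradients, Hessians and critical points of $\sA$ refer to the function $\sA(\cdot)$ on $\TT$. The \emph{depth} of $x$ is $m_d-\sA(x)$, which may be negative.

If $\|\sA\|\le C\sqrt d$, then the derivatives of $\sA(\cdot)$ of each fixed order are $O(\sqrt d)$ in operator norm. A critical point $x$ with Hessian at most $-c\sqrt d$ is then the only critical point within some constant distance $c'$, and within that distance
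\begin{equation}\label{eq:well}
\sA(x')\le\sA(x)-c'\sqrt d\,|x'-x|^2 .
\end{equation}
We use without comment Sudakov's minoration, concentration of Lipschitz functions on Gaussian space and on $SO(d)$, and Talagrand's inequality for convex Lipschitz functions \citep[see][]{V18}.

\subsection{Critical Points of Gaussian Tensors}

Let $\bo=(\be_1,\dots,\be_1)$. The gradient of $\sG$ at $\bo$ is $(g_1,\dots,g_p)$, with $g_k\perp\be_1$. It consists of the entries with exactly one index different from $1$. The Hessian is $W-\sG(\bo)I$, where $W$ consists of the entries with exactly two such indices and is distributed as in Section 2.

Let $\sG^u$ be $\sG$ with $\sG(\bo)$ replaced by $u$ and the $g_k$ by zero, and let $D_u=|\det(uI-W)|/P_d(u)$. Critical points come in classes of $2^{p-1}$, obtained by changing an even number of signs. For a nonnegative rotation invariant $\Phi$, the Kac--Rice formula \citep[Chapter 6]{AW09} reads
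\begin{equation}\label{eq:KR}
\EE\sum_{x:\ \sG(x)\in J}\Phi(\sG,x)=\int_J\Lambda_d(u)\,\EE[D_u\Phi(\sG^u,\bo)]\,du,
\end{equation}
where the sum is over classes of critical points.

For $a\ge2\sqrt{p-1}$, let $\omega=\omega(a)\ge\sqrt{p-1}$ solve $a=\omega+(p-1)/\omega$, and put
$$
\Theta(a)=\tfrac12\{p\log\omega^2-\omega^2-p+2+(p-1)/\omega^2\}.
$$
For $a>2\sqrt{p-1}$ we have $a\omega>2(p-1)$, and hence
\begin{equation}\label{eq:slope}
\Theta'(a)=\frac1\omega-\omega=\frac p\omega-a<-\frac{p-2}{2(p-1)}\,a .
\end{equation}
Also $\Theta(2\sqrt{p-1})=\frac p2\log(p-1)-(p-2)>0$, because $\log(1+t)>2t/(2+t)$ for $t>0$. So $\Theta$ has a unique zero $a_p$, and $\Theta'(a_p)=-\theta_p$. Integrating \eqref{eq:slope} gives
\begin{equation}\label{eq:abar}
a_p^2<\bar a^2:=\frac{2p(p-1)\log(p-1)}{p-2}.
\end{equation}
Fix $2\sqrt{p-1}<a''<a'<a_p$, and let $\Omega=\{\|W\|\le a''\sqrt d\}$.

\begin{lemma}\label{le:det}
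Uniformly in $u\ge a'\sqrt d$ and $0\le t\le1$, we have $P_d(u)>0$, $\EE D_u\to1$, $\EE D_u^2\le C$, $\EE[D_u;\Omega^c]\le e^{-cd}$, and
\begin{equation}\label{eq:incr}
\log\Lambda_d(u+t/\sqrt d)-\log\Lambda_d(u)=t\,\Theta'(u/\sqrt d)+o(1).
\end{equation}
Moreover, $m_d/\sqrt d\to a_p$.
\end{lemma}

\begin{proof}
Each row of $W$ has $(p-1)(d-1)$ nonzero entries. Therefore the spectral distribution of $W/\sqrt d$ tends to the semicircle law of variance $p-1$, and $\EE\|W\|/\sqrt d\to2\sqrt{p-1}$ \citep[Theorem 1.1 and Section 4]{BvH16}. In particular $\PP(\Omega^c)\le e^{-cd}$. At $a$, this semicircle law has Stieltjes transform $1/\omega$ and logarithmic potential $\log\omega+(p-1)/(2\omega^2)$.

We regularize the determinant in the usual way \citep[cf.][]{BBM22}. Let
$$
X_u=\sum_i\log\max\{|u-\lambda_i(W)|,(a'-a'')\sqrt d\}.
$$
By the Hoffman--Wielandt inequality, $X_u$ is a $C$-Lipschitz function of the entries, so $X_u-\EE X_u$ is subgaussian with a bounded parameter. We have $|\det(uI-W)|\le e^{X_u}$ always, and $\det(uI-W)=e^{X_u}$ on $\Omega$. By Cauchy--Schwarz, $P_d(u)=(1+O(e^{-cd}))\EE e^{X_u}$, and the claims on $D_u$ follow.

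Next, $X_{u+t/\sqrt d}-X_u$ is bounded and equals $tp/\omega(u/\sqrt d)+o_p(1)$. This gives \eqref{eq:incr}. Finally, Stirling's formula gives $d^{-1}\log\Lambda_d(a\sqrt d)\to\Theta(a)$ for $a\ge a'$. Together with \eqref{eq:incr}, this locates $m_d$.
\end{proof}

By \eqref{eq:incr}, $\Lambda_d(u(s))/(\theta_p\sqrt d)\to e^{-s}$ locally uniformly. Let $N(\Delta)$ be the number of critical points of $\sG$ of depth at most $\Delta$. Then \eqref{eq:KR} and \eqref{eq:incr} give
\begin{equation}\label{eq:first}
\PP(\|\sG\|>m_d+\Delta)\le Ce^{-\theta_p\sqrt d\Delta/2},\qquad \EE N(\Delta)\le Ce^{C\sqrt d\Delta},
\end{equation}
the first for all $\Delta\ge0$ and the second for $0\le\Delta\le c\sqrt d$.

\begin{lemma}\label{le:wells}
For $0\le\Delta\le c\sqrt d$, the following hold with probability at least $1-Ce^{-c\sqrt d\Delta}$. First, $\|\sG\|\le m_d+\Delta$. Second, the critical points of depth at most $5\Delta$ are $c$-separated. Third, every $x\in\BB$ of depth at most $5\Delta$ is within $C(\Delta/\sqrt d)^{1/2}$ of one of them.
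\end{lemma}

\begin{proof}
Consider the critical points of depth at most $\delta\sqrt d$ whose Hessian is not below $-(a'-a'')\sqrt d$. By Lemma \ref{le:det} their expected number is at most $Ce^{C\delta d-cd}$, which is exponentially small for small $\delta$. With \eqref{eq:first} and \eqref{eq:well}, this gives the first two claims.

For the third, normalizing the factors of $x$ moves it by $O(\Delta/\sqrt d)$ and does not increase its depth. Maximize $\sG$ over the connected component of this point in $\{\sG\ge m_d-5\Delta\}\subset\TT$. By \eqref{eq:well}, the component lies within $C(\Delta/\sqrt d)^{1/2}$ of the maximizer.
\end{proof}

For $x,y\in\TT$ write $r_k=\langle x_k,y_k\rangle$ and $\rho_k=\prod_{l\ne k}r_l$.

\begin{lemma}\label{le:pairs}
Fix $K,\delta>0$. The expected number of pairs $x,y$ of local maxima of $\sG$ with both values at least $u(-K)$, $\max_k|r_k|\ge d^{-0.45}$ and $\max_k|\rho_k|\le1-\delta$ tends to zero.
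\end{lemma}

\begin{proof}
We bound each factor in the Kac--Rice formula for pairs. The bounds depend on the two values only through their absolute values, so we may derive them for $r_k=\cos\phi_k\in(0,1)$. Put
$$
\rho=\prod_kr_k,\quad r=\rho^{1/p},\quad \ell=\frac{1-r^{2p-2}}{1-r^2}\in[1,p-1],\quad Q=\prod_k\frac{1-r_k^2}{1-\rho_k^2}.
$$

\emph{Volume and transverse gradients.} Under the uniform measure the $r_k$ are independent, with density at most $C\sqrt d(1-r_k^2)^{(d-3)/2}$. In mode $k$, the components of the two gradients orthogonal to $x_k$ and $y_k$ form $d-2$ independent pairs with correlation $\rho_k$. Their density at zero, over all modes, is $(2\pi)^{-p(d-2)}\prod_k(1-\rho_k^2)^{-(d-2)/2}$. They are independent of the other variables below.

We need two bounds on $Q$. Fix $r_1^2r_2^2=t$ and $\prod_{l\ge3}r_l^2=v$. Then $Q$ is proportional to $(1-\sigma+t)/(1-v\sigma+v^2t)$, where $\sigma=r_1^2+r_2^2$, and this is nonincreasing in $\sigma$. So for given $\rho$, $Q$ is largest when all $r_k$ equal $r$.

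Next, reading indices cyclically, $Q$ is the product of the ratios $(1-r_k^2)/(1-\rho_{k-1}^2)\le1$. If $r_k$ is the largest overlap, then $v'=\rho_{k-1}^2/r_k^2\le r_k^2$ because $p\ge3$. Hence $v'\le\rho_{k-1}\le1-\delta$. Altogether,
\begin{equation}\label{eq:Q}
Q\le\ell^{-p},\qquad Q\le1-\delta\max_kr_k^2 .
\end{equation}

\emph{Values and longitudinal gradients.} Let $L_k$ be the derivative of $\sG$ at $x$ as $x_k$ turns toward $y_k$. Let $L_k'$ be the derivative at $y$ as $y_k$ turns toward $x_k$. In the product basis formed from the pairs $\{x_k,y_k\}$, the variables $\sG(x),L$ are equivalent to the coordinates with at most one factor $y_k$. Likewise $\sG(y),L'$ are equivalent to those with at most one factor $x_k$. These two sets of coordinates are disjoint because $p\ge3$. So the covariance determinant of all $2p+2$ variables is at least $c\prod_k(1-r_k^2)^C$.

Put $H^\pm=(\sG(x)\pm\sG(y))/\sqrt2$ and $L^\pm=(L\pm L')/\sqrt2$. By symmetry $(H^+,L^+)$ and $(H^-,L^-)$ are independent, and $\Var H^-\le1$. Differentiating the covariance $\prod_k\cos\phi_k$ gives, for $t\in\RR^p$,
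$$
\Var\Big(H^+-\sum_kt_k\cot\phi_k\,L_k^+\Big)=1+\rho\Big(1-\sum_kt_k\Big)^2+\sum_kt_k^2\,\frac{r_k^2-\rho}{1-r_k^2}.
$$
If $r_k^2\le\rho$ for some $k$, then $t=\be_k$ shows that $\Var(H^+\mid L^+)\le1$. Otherwise the minimum over $t$ is $1+1/(\rho^{-1}+S)$, where
$$
S=\sum_k\frac{1-r_k^2}{r_k^2-\rho}\ge p\,\frac{1-r^2}{r^2-\rho}
$$
by convexity in $\log r_k$. In both cases $\Var(H^+\mid L^+)\le1/(1-\psi)$, where, with $b=r^{p-2}$,
\begin{equation}\label{eq:psi}
\psi=\frac{b(\ell-1)}{(1+b)(\ell+(p-1)b)}\le\frac{\ell-1}{4\sqrt{(p-1)\ell}}\le\frac{p-2}{4(p-1)}\,\frac{\log\ell}{\log(p-1)}\le\frac{\log(1/Q)}{2\bar a^2}.
\end{equation}
The three inequalities use the AM--GM inequality, the convexity of $(\ell-1)/\sqrt\ell$ in $\log\ell\ge0$, and \eqref{eq:Q}. Thus the density of $(\sG(x),\sG(y),L,L')$ at $(u,v,0,0)$ is at most
$$
C\prod_k(1-r_k^2)^{-C}\exp\{-(1-\psi)(u^2+v^2)/2\}.
$$

\emph{Determinants.} At a local maximum with value $u$, the negative Hessian is positive semidefinite with diagonal entries $u$. By Fischer's inequality its determinant is at most $u^p|\det(uI-W')|$, where $W'$ is the compression to the directions orthogonal to $x_k$ and $y_k$ in every mode. This compression is independent of the values and gradients, and it is distributed as $W$ with $d$ replaced by $d-1$.

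Embed $W'$ in an unconditioned copy of $W$. On $\Omega$ we have $u^p\det(uI-W')\le C\det(uI-W)$. The concentration in the proof of Lemma \ref{le:det} applies to both matrices, so $u^{2p}\EE\det(uI-W')^2\le CP_d(u)^2$. By Cauchy--Schwarz, the two determinants contribute at most $CP_d(u)P_d(v)$.

\emph{Conclusion.} The expected number of pairs is therefore at most
$$
d^C\sup Q^{d/2-C}\Big(\int_{u(-K)}^\infty\Lambda_d(u)e^{\psi u^2/2}du\Big)^2\le d^C\sup Q^{d/2-C}e^{\psi m_d^2},
$$
with suprema over the allowed overlaps. Here we used \eqref{eq:slope}, \eqref{eq:incr} and $\psi\le(p-2)/(4p-4)$. By \eqref{eq:psi} and \eqref{eq:abar}, the right side is at most $d^C\sup Q^{cd}$. By \eqref{eq:Q}, this is at most $d^C\exp(-cd^{0.1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gauss}]
Let $F_d(s)=\PP(\|\sG\|\le u(s))$, and write $u=u(s)$ with $|s|\le K$. The norm is differentiable almost everywhere, so its maximizer is almost surely unique up to signs. By \eqref{eq:KR},
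\begin{equation}\label{eq:ode}
F_d'(s)=(e^{-s}+o(1))\,\EE[D_u;\|\sG^u\|\le u].
\end{equation}
In particular $F_d'$ is bounded on $[-K,K]$. We show that the expectation equals $F_d(s)+o(1)$ in $L^1[-K,K]$. With $r_k$ and $\rho_k$ the overlaps of $x$ with $\bo$,
\begin{equation}\label{eq:couple}
\sG^u(x)-\sG(x)=(u-\sG(\bo))\prod_kr_k-\sum_k\rho_k\langle g_k,x_k\rangle .
\end{equation}

First let $x$ maximize $\sG$. By rotation invariance we may compute as if $\bo$ were uniform and independent of $\sG$. Then $r_k=O_p(d^{-1/2})$. The value of $\sG$ at $\bo$ with its $k$th factor replaced by $x_k$ is $\langle g_k,x_k\rangle+r_k\sG(\bo)$, and it has conditional second moment at most $\|\sG\|^2/d$. So \eqref{eq:couple} is $O_p(1/d)$, and $\|\sG^u\|\ge\|\sG\|-O_p(1/d)$.

Next suppose that $\|\sG^u\|>u$, and let $x$ maximize $\sG^u$. We work under the measure $D_u\,d\PP\,ds$ and discard sets of measure $o(1)$. We may assume $\Omega$ and $\|\sG^u\|\le C\sqrt d$, so that \eqref{eq:well} holds at $\bo$.

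Then $\max_k|\rho_k|\le1-\delta$ for a small constant $\delta$. Indeed, otherwise $p-1$ factors of $x$ are close to $\be_1$ after a change of signs. The remaining factor is proportional to the contraction of $\sG^u$ with these, so it is close to $\be_1$ as well. This contradicts \eqref{eq:well}.

By Lemma \ref{le:pairs} and \eqref{eq:KR}, we may now assume $\max_k|r_k|\le d^{-0.45}$. Since $(x,D_u)$ is independent of $(\sG(\bo),g_1,\dots,g_p)$, the difference \eqref{eq:couple} is $O_p(d^{-0.85})$. Hence $\|\sG\|>u-O_p(d^{-0.85})$.

Both errors are $o(d^{-1/2})$, while $F_d'$ and $\EE D_u^2$ are bounded. We may therefore replace the expectation in \eqref{eq:ode} by $\EE[D_u;\|\sG\|\le u]$.

Let $D_u^{(i)}$ be defined like $D_u$, but at $(\be_i,\dots,\be_i)$. By symmetry, we may further replace $D_u$ by $d^{-1}\sum_iD_u^{(i)}$. Because $p\ge3$, $D_u^{(i)}$ depends only on entries with an index equal to $i$. Each entry thus affects at most $p$ of these variables, and the Hoeffding decomposition gives $\Var(\sum_iD_u^{(i)})\le p\sum_i\Var D_u^{(i)}\le Cd$. Consequently $\EE[D_u;\|\sG\|\le u]=F_d(s)+o(1)$.

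Every subsequential limit of $F_d$ therefore solves $F'=e^{-s}F$. It satisfies $F(\infty)=1$ by \eqref{eq:first}, so $F(s)=\exp(-e^{-s})$.
\end{proof}

\subsection{A One-Sided Comparison}

Assume \eqref{eq:tail}. Choose $\eta=\eta_d\to0$, with $\eta\ge1/\log d$, so slowly that $d^p\PP(|E|>\eta\sqrt d/2)\to0$. We may condition every entry to be at most $\eta\sqrt d/2$ in absolute value. Up to logarithmic factors, this shifts the mean by $O(d^{1/2-p})$ and the variance by $O(d^{1-p})$. Standardizing again therefore changes the norm by an additive $o(d^{-1/2})$ and a factor $1+o(1/d)$. It suffices to treat the resulting law $\nu_0$. This law is supported on $[-\eta\sqrt d,\eta\sqrt d]$ and satisfies $\nu_0(|t|>T)\le CT^{-2p}$.

Fix a small $\eps>0$ depending only on $p$. We pass from $\nu_0$ to the normal law in three stages, with the following parameters and $B_0=1$:
$$
\begin{array}{c|ccc}
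j&1&2&3\\\hline
B_j&d^{1/5}&d^{1/2-1/(4p)}&\eta\sqrt d\\
\Delta_j&d^{p\eps}&d^{-0.15}&d^{-1/4}
\end{array}
$$
Let $\nu_j$ be obtained from $\nu_0$ by replacing its restriction to $[-B_j,B_j]$ with the multiple of a normal law that has the same moments of order $0$, $1$ and $2$. Then $\nu_3$ is standard normal. The reason for the stages is that replacing larger entries requires better delocalization. We can prove this only once the smaller entries have been made Gaussian.

Fix $j$ and put $B=B_{j-1}$. Until the last step of the proof, $\sE$ has iid entries with law $\nu=(1-\mu)\nu_{j-1}+\mu\nu_j$, and all estimates are uniform in $\mu\in[0,1]$. This law has mean zero and variance one, and
\begin{equation}\label{eq:law}
\nu(|t|>T)\le C\max(T,B)^{-2p}\quad(T\ge\log d),\qquad \int|t|^3\,|\nu-\nu_3|(dt)\le CB^{-3}.
\end{equation}
Write $\Gamma(T)=\max(T,B)^{1-2p}$. Let $\sE^{>T}$ retain only the entries exceeding $T$ in absolute value. A \emph{slice} is the set of entries with one given index fixed. An event is \emph{overwhelming} if its probability is $1-O(d^{-K})$ for every $K$. The following routine bounds are proved in the appendix.

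\begin{lemma}\label{le:crude}
The following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] $\max_I|E_I|\le\eta\sqrt d$, $\|\sE\|\le C\sqrt d$, and $\|\sE^{>d^{1/4}}\|=o(\sqrt d)$.
\item[(b)] For all $T\ge d^{0.1}$, $\sum_I|E_I|\one\{|E_I|>T\}\le C(d^p\Gamma(T)+\sqrt d\log^2d)$. The same holds for the sum over any slice, with $d^{p-1}$ in place of $d^p$.
\item[(c)] For all unit vectors $y_1,\dots,y_p$ with at most $d^{1-2\eps}$ nonzero coordinates each, $|\sE(y)|=o(\sqrt d)$. The contraction of $\sE$ with any $p-1$ of them has length at most $(1+o(1))\sqrt d$.
\end{enumerate}
\end{lemma}

Given a precision $\Delta\in[\Delta_j/2,p\sqrt d]$, put
$$
\alpha=\theta_p\sqrt d/8,\qquad \beta=d^{1+\eps}/\Delta\ge\alpha .
$$

\begin{lemma}\label{le:comp}
Let $M(\sA)=\max_{v\in V}\{\sum_Ia_I(v)A_I+a_0(v)\}$, where $\log|V|\le Cd\log d$ and $|a_I(v)|\le b_I$. Let $d^{0.1}\le T_I\le1/(\beta b_I)$, and let $\bar\sE$ have entries $\bar E_I=E_I\one\{|E_I|\le T_I\}$. There is a constant $C_0$ such that, whenever $\sigma_I^2\ge1+C_0/(B^3T_I)$,
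$$
\EE e^{\alpha M(\bar\sE)}\le\exp\Big\{o(\alpha\Delta)+C\alpha\sum_Ib_I\Gamma(T_I)\Big\}\,\EE e^{\alpha M((\sigma_IG_I)_I)} .
$$
\end{lemma}

\begin{proof}
Let $\Psi=[\sum_v\exp\{\beta(\sum_Ia_I(v)A_I+a_0(v))\}]^{\alpha/\beta}$. Then $e^{\alpha M}\le\Psi\le e^{\alpha M+o(\alpha\Delta)}$. Regard $\Psi$ as a function of one entry $t=A_I$, and take moments of $a_I$ under the Gibbs measure on $V$. We find
$$
\Psi'=\alpha\langle a_I\rangle\Psi,\qquad \Psi''=\alpha\{\alpha\langle a_I\rangle^2+\beta\Var(a_I)\}\Psi\ge0,\qquad |\Psi'''|\le5\beta b_I\Psi''.
$$
Let $R(t)=\Psi(t)-\Psi(0)-\Psi'(0)t\ge0$. For all real $t$,
$$
\left|R(t)\one\{|t|\le T_I\}-\Psi''(0)t^2/2\right|\le C\Psi''(0)|t|^3/T_I .
$$
Integrating against $\nu-\nu_3$ and using \eqref{eq:law},
$$
\EE\Psi(\bar E_I)\le\EE\Psi(G_I)+C\Psi''(0)/(B^3T_I)+C\alpha b_I\Gamma(T_I)\Psi(0).
$$
By convexity, $\EE\Psi(\sigma G_I)$ is nondecreasing in $\sigma\ge0$. For $1\le\sigma^2\le2$, its derivative in $\sigma^2$ is $\frac12\EE\Psi''(\sigma G_I)\ge c\Psi''(0)$. So for large $C_0$, the right side above is at most $(1+C\alpha b_I\Gamma(T_I))\EE\Psi(\sigma_IG_I)$. Now replace the entries one at a time.
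\end{proof}

We apply the lemma to subsets of $\BB$ or $\BB^3$ by passing to a $d^{-2p}$-net of the subset. By Lemma \ref{le:crude}(a), the resulting error is negligible.

On the Gaussian side we use the following consequence of \eqref{eq:first} and Cauchy--Schwarz. If $M\le\|\sG\|$ and $\PP(M\ge m_d-\Delta)\le Ce^{-c\sqrt d\Delta}$, then
\begin{equation}\label{eq:mgf}
\EE e^{\alpha'(M-m_d)}\le Ce^{-c'\sqrt d\Delta}\qquad\text{for }\alpha\le\alpha'\le3\alpha/2 .
\end{equation}

Let $\tau=d^{-1/2+\eps}$, and call $z\in\BB$ \emph{flat} if $\|z\|_\infty\le\tau$. For flat points we take $b_I=\tau^p$ and
$$
T_I=T_0:=1/(\beta\tau^p)=\Delta d^{p/2-1-(p+1)\eps}.
$$
We claim that
\begin{equation}\label{eq:flat}
\sqrt d/(B^3T_0)=o(\Delta),\qquad (d\tau)^p\Gamma(T_0)=o(\Delta).
\end{equation}
The first holds because $B^3\Delta^2\gg d^{(p+1)\eps}$ in each stage. For $j\le2$, the second quantity is at most $\Delta d^{p-1-\eps}T_0^{-2p}$, and $T_0\ge d^{(p-1)/(2p)}$. For $j=3$, it is at most $(d\tau)^pB_2^{1-2p}\le d^{-1/2}$.

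By \eqref{eq:flat} and Lemma \ref{le:crude}(b), truncation at $T_0$ changes $\sE(z)$ by $o(\Delta)$ for every flat $z$. Moreover, Lemma \ref{le:comp} applies with a common $\sigma=1+o(\Delta/\sqrt d)$. Markov's inequality and \eqref{eq:mgf} now give the following.

\begin{lemma}\label{le:transfer}
Let $V$ be a deterministic set of triples of flat points, and let
$$
M_V(\sA)=\sup_{(z,z',z'')\in V}\tfrac13\{\sA(z)+\sA(z')+\sA(z'')\}.
$$
If $\PP(M_V(\sG)\ge m_d-\Delta)\le Ce^{-c\sqrt d\Delta}$, then $M_V(\sE)\le m_d-c'\Delta$ with overwhelming probability. Here $c'>0$ depends only on $c$ and $p$.
\end{lemma}

\subsection{Regularity of the Highest Critical Points}

For $x\in\TT$ write $x=y+z$, where $y$ collects the coordinates exceeding $\tau$ in absolute value. We call $z$ the flat part of $x$, and put $q(x)=|y|^2$.

\begin{lemma}\label{le:deloc}
With overwhelming probability, $\sE(x)\le m_d-c\sqrt d\,q(x)$ for all $x\in\TT$ with $\sqrt d\,q(x)\ge\Delta_j$.
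\end{lemma}

\begin{proof}
Rounding the coordinates of $y$ toward zero to multiples of $d^{-2}$ changes $\sE(x)$ by $O(1/d)$. Fix such a rounded $y$. The support $S_k$ of $y_k$ has size at most $d^{1-2\eps}$, and the nonzero coordinates are at least $\tau/2$ in absolute value. Put $q=|y|^2$ and $\Delta=q\sqrt d\ge\Delta_j/2$, and note that $\|y\|_1\le2q/\tau$. We bound $\sE(y+z)$ over flat $z$ with $z_k$ supported off $S_k$ and $|z_k|^2\le1-|y_k|^2$.

Say that $I$ has class $n$ if $i_k\in S_k$ for exactly $n$ values of $k$. For $n\le p-2$, let $b_I$ be the product of $\tau^{p-n}$ and those $n$ numbers $|y_{ki_k}|$. Take $T_I=1/(\beta b_I)$ if $n\le1$, and $T_I=d^{1/4}$ if $2\le n\le p-2$.

\emph{Truncation.} We check that $\sum_Ib_I\Gamma(T_I)=o(\Delta)$. We also check that, on the event of Lemma \ref{le:crude}, truncation at the $T_I$ changes $\sE(y+z)$ by $o(\Delta)$. Class $0$ is covered by \eqref{eq:flat}.

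In class $1$, we have $T_I\ge T_1:=\sqrt q\,d^{(p-2)/2-p\eps}\ge d^{0.1}$. If $j\le2$, then $q\ge d^{-0.65}/2$, and $\sum y_{ki}^{2p}\le q^p$ gives
$$
\sum_Ib_I\Gamma(T_I)\le\beta^{-1}\sum_IT_I^{-2p}\le\Delta d^{p-2}T_1^{-2p}=o(\Delta).
$$
If $j=3$, the sum is at most $\|y\|_1(d\tau)^{p-1}B_2^{1-2p}=o(q)$. The slice bound in Lemma \ref{le:crude}(b) adds $C\|y\|_1\tau^{p-1}\sqrt d\log^2d=o(\Delta)$ to the cost of truncation.

In classes $2,\dots,p-2$, we have $b_I\le q\tau^2$, so $\beta b_IT_I\le1$. Also $\sum_Ib_I\le Cqd(d\tau)^{p-2}$, whence $\sum_Ib_I\Gamma(T_I)\le Cqd^{1/4+p\eps}=o(\Delta)$. Each term in these classes contains two factors from $y$, so truncation costs at most $Cq\|\sE^{>d^{1/4}}\|=o(\Delta)$.

Finally, class $p$ contributes $o(\Delta)$ by Lemma \ref{le:crude}(c), and we drop it.

\emph{Comparison.} Class $p-1$ contributes $\sum_k\langle h_k,z_k\rangle$, where $h_k$ is the contraction of $\sE$ with $(y_l)_{l\ne k}$, restricted to $S_k^c$. The $h_k$ are independent of the other classes. Condition on them, and assume $|h_k|\le(1+o(1))\sqrt d\prod_{l\ne k}|y_l|$, as in Lemma \ref{le:crude}(c).

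Let $M$ be the supremum over $z$ of the truncated expression. Apply Lemma \ref{le:comp} with $\sigma_I=\sigma\kappa^n$ in class $n$, where $\sigma=1+o(q)$ and $\kappa\downarrow1$ sufficiently slowly. On the Gaussian side, remove the flatness constraint on $z$.

The resulting expectation is convex in $(h_k)$ and invariant under a rotation of each $h_k$ separately. It is therefore nondecreasing in each $|h_k|$. With probability at least $1/2$, the corresponding contractions of $\sigma\kappa^{p-1}\sG$ are all at least as long as the $h_k$. We may thus substitute them at the cost of a factor $2$. Restoring a Gaussian term of class $p$ by Jensen's inequality, we obtain
$$
\EE[e^{\alpha M}\mid h]\le2e^{o(dq)}\,\EE\exp\{\alpha\sigma\max_z\sG(\kappa y+z)\}.
$$

\emph{The Gaussian bound.} The last maximum is attained with $|z_k|^2=1-|y_k|^2$, and then each factor of $\kappa y+z$ has length $1+o(q)$. Choose $k$ with $|y_k|^2\ge q/p$. The maximum is at most $(1+o(q))M'$, where
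$$
M'=\max\{\sG(x):x\in\TT,\ \langle x_k,y_k/|y_k|\rangle^2\ge q/p\}.
$$
Apply Lemma \ref{le:wells} with $c_1\Delta$ in place of $\Delta$, for a small constant $c_1$. On its event, $M'\ge m_d-c_1\Delta$ forces a critical point of depth at most $5c_1\Delta$ whose squared overlap with $y_k/|y_k|$ is at least $q/(4p)$. By \eqref{eq:first} and rotation invariance, the expected number of these is at most $C\exp\{Cc_1dq-dq/(8p)\}$.

So \eqref{eq:mgf} applies to $M'$, and $\EE[e^{\alpha M}\mid h]\le e^{\alpha m_d-cdq}$. By Markov's inequality, $M\le m_d-c\Delta$ except with conditional probability $e^{-cdq}$. The union bound over $y$ costs at most
$$
\sum_{y\ne0}e^{-cd|y|^2}\le(1+2d^2e^{-cd\tau^2/4})^{pd}-1,
$$
which is smaller than any power of $d$.
\end{proof}

Call a critical point a \emph{top point} if its depth is at most $2\Delta_1$.

\begin{proposition}\label{pr:reg}
With overwhelming probability, every tensor $\sA$ obtained from $\sE$ by changing one entry by at most $2\eta\sqrt d$ satisfies $\|\sA\|\le C\sqrt d$ and the following.
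\begin{enumerate}
\item[(R1)] For $\Delta\ge\Delta_j$, every $x\in\TT$ of depth at most $\Delta$ has $q(x)\le C\Delta/\sqrt d$.
\item[(R2)] The Hessian at every top point is at most $-c\sqrt d$.
\item[(R3)] For $\Delta_j\le\Delta\le2\Delta_1$, at most $e^{C\sqrt d\Delta}$ critical points have depth at most $\Delta$.
\item[(R4)] For all top points $x,x',x''$, not necessarily distinct, and all $k$, $|\sum_ix_{ki}x'_{ki}x''_{ki}|\le2d^{-0.6}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $|x^I|\le q(x)+\tau^3$, the change of one entry alters the value at $x$ by $o(\sqrt d)q(x)+o(\Delta_j)$, and the value at a flat point by $o(\Delta_j)$. So (R1) follows from Lemma \ref{le:deloc}. In particular, top points satisfy
\begin{equation}\label{eq:l4}
\|x_k\|_4^4\le\tau^2+q(x)^2\le Cd^{-1+2p\eps}.
\end{equation}
Expanding $\sA(x-y)$ and using $\langle x_k,y_k\rangle=|y_k|^2$, we see that the flat part $z$ of any $x\in\TT$ satisfies
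\begin{equation}\label{eq:cut}
\sA(z)\ge\sA(x)-C\sqrt d\,q(x)-|\nabla\sA(x)|\sqrt{q(x)} .
\end{equation}
Thus, if $x$ is a critical point of depth at most $\Delta\ge\Delta_j$, then $\sE(z)\ge m_d-C\Delta$.

\emph{Proof of (R2).} Fix a small $\delta>0$. Let $V$ consist of the triples $(z,z,z')$ of flat points with $\delta/2\le|z-z'|\le2\delta$, and let $\Delta=c_1\delta^2\sqrt d$ with $c_1$ small. Suppose that $M_V(\sG)\ge m_d-\Delta$ on the event of Lemma \ref{le:wells}. Then both points of a maximizing triple have depth at most $5\Delta$, so they lie within $\delta/8$ of critical points. These critical points are distinct but within $3\delta$ of each other, which is impossible. By Lemma \ref{le:transfer},
$$
M_V(\sE)\le m_d-c\delta^2\sqrt d
$$
with overwhelming probability, where $c$ does not depend on $\delta$.

Now suppose that the Hessian at a top point $x$ has an eigenvalue at least $-\delta\sqrt d$. Move a distance $\delta$ from $x$ along the corresponding geodesic, to a point $x'$. This point has depth at most $C\delta^3\sqrt d$ and gradient at most $C\delta\sqrt d$. By (R1), $q(x')\le C\delta^3$. The flat parts of $x$ and $x'$ then form a triple in $V$, and \eqref{eq:cut} gives $M_V(\sE)\ge m_d-C\delta^{5/2}\sqrt d$. For small $\delta$ this is a contradiction.

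\emph{Proof of (R3).} We perturb by an independent Gaussian tensor, a familiar device for studying near-maximizers \citep[cf.][]{DEZ15}. It suffices to consider dyadic multiples $\Delta$ of $\Delta_j$. Let $\sG'$ be an independent copy of $\sG$, and let $\zeta^2=\Delta/\sqrt d$. Apply Lemma \ref{le:comp} to flat points, conditionally on $\sG'$, with $a_0(z)=\zeta\sG'(z)$. The Gaussian side is at most
$$
\EE\exp\{\alpha(\sigma^2+\zeta^2)^{1/2}\|\sG\|\}\le e^{\alpha m_d+C\alpha\Delta}.
$$
Hence $\sE(z)+\zeta\sG'(z)\le m_d+C\Delta$ for all flat $z$, with overwhelming probability.

By Fubini's theorem, for an overwhelming set of $\sE$ this bound has conditional probability at least $1/2$. For such $\sE$, the expected supremum of $\sG'$ over the flat points with $\sE(z)\ge m_d-C\Delta$ is at most $C\Delta/\zeta=C(\sqrt d\Delta)^{1/2}$. By (R2), the flat parts of top points from different sign classes define rank-one tensors that are $c$-separated. Sudakov's minoration gives (R3).

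\emph{Proof of (R4).} Let $\phi$ clip a number to $[-\tau,\tau]$, and put $\Xi(v,v',v'')=\sum_i\phi(v_i)\phi(v'_i)\phi(v''_i)$. On the unit ball, $\Xi$ is $\tau$-Lipschitz in each argument. For $O$ uniform in $SO(d)$, the variable $\Xi(Ov,Ov',Ov'')$ has mean zero. It therefore exceeds $d^{-0.6}/2$ in absolute value with probability at most $2\exp(-cd^{0.8-2\eps})$.

Take $\Delta=d^{0.05}$. By \eqref{eq:first}, $N(5\Delta)\le\exp(d^{0.6})$ except with probability $\exp(-d^{0.6}/2)$. By rotation invariance and a union bound, $|\Xi|\le d^{-0.6}/2$ in every mode for all triples of these critical points of $\sG$, except with twice that probability.

Let $V$ be the set of flat triples with $|\Xi|\ge d^{-0.6}$ in some mode. Since $\tau(\Delta/\sqrt d)^{1/2}=o(d^{-0.6})$, Lemma \ref{le:wells} shows that $V$ satisfies the hypothesis of Lemma \ref{le:transfer}. So $M_V(\sE)\le m_d-cd^{0.05}$, and flat parts of top points of $\sA$ never form a triple in $V$. Finally, by \eqref{eq:l4} and H\"older's inequality, passing to flat parts changes the sum in (R4) by at most $d^{-3/4+C\eps}$.
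\end{proof}

\subsection{Comparison on the Scale of the Fluctuations}

Fix $s\in\RR$ and $\gamma\in\{d^{1/2+\eps/2},d^{1/2+\eps}\}$. Let $\chi_0:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Define
$$
Z=Z_{\gamma,s}(\sA)=\sum_{x\text{ critical}}\pi(x)\,\chi_0\Big(\frac{\sA(x)-m_d}{\Delta_1}\Big),\qquad \pi(x)=e^{\gamma(\sA(x)-u(s))},
$$
and let $F=e^{-Z}\in[0,1]$. Only top points contribute to $Z$.

\begin{proposition}\label{pr:fine}
In each of the three stages, $|\frac{\partial}{\partial\mu}\EE F(\sE)|\le d^{-c}$.
\end{proposition}

\begin{proof}
\emph{Step 1: one critical value as a function of one entry.} Let $\sA$ be as in Proposition \ref{pr:reg}, and let $x$ be a top point. Put $w_I=w_I(x)=\prod_k(|x_{ki_k}|+d^{-1/2})$. By \eqref{eq:l4},
\begin{equation}\label{eq:w4}
\sum_I(\gamma w_I)^4\le d^{2-p+C\eps}.
\end{equation}
Use the chart $x_k(\xi)=(1-\xi_k^\top\xi_k)^{1/2}x_k+\xi_k$, with $\xi_k$ in the complexification of $x_k^\perp$. Let $f(\xi)=\sA(x(\xi))$ and $\phi_I(\xi)=x(\xi)^I$. By (R2), $R=-(\nabla^2f(0))^{-1}$ has norm at most $C/\sqrt d$.

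For $|\xi|\le2d^{-1/2}$ we have $|\phi_I|\le Cw_I$. Cauchy's estimates then give $|\nabla\phi_I|\le C\sqrt d\,w_I$ and $\|\nabla^2\phi_I\|\le Cdw_I$ for $|\xi|\le d^{-1/2}$. So for complex $t$ with $|t|\le c/(\sqrt d\,w_I)$, the map
$$
\xi\mapsto\xi+R(\nabla f(\xi)+t\nabla\phi_I(\xi))
$$
is a contraction of the ball $|\xi|\le d^{-1/2}$. Its fixed point $\xi(t)$ is holomorphic in $t$. For real $t$, it gives a critical point of the tensor with $t$ added to entry $I$. The critical value $h(t)$ satisfies $h'(t)=\phi_I(\xi(t))$, and therefore
\begin{equation}\label{eq: hder}
|h'(t)|\le Cw_I,\qquad |h^{(n)}(0)|\le Cw_I(\sqrt d\,w_I)^{n-1}\quad(1\le n\le4).
\end{equation}
Along this path, $w_I$ changes by at most a constant factor.

\emph{Step 2: derivatives of $F$.} Let $\tilde Z=\sum_x\pi(x)$ and $Y_I=\sum_x\pi(x)(\gamma w_I(x))^4$, with sums over top points. Since $\gamma\gg\sqrt d$, (R3) shows that the points of depth greater than $\Delta_j$ contribute at most $e^{-d^c}$ to these sums. In particular $\tilde Z\le Z+1$.

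By (R2), $Z$ is a smooth function of each entry. By \eqref{eq: hder}, $|\partial_I^nZ|\le C\sum_x\pi(x)(\gamma w_I)^n$. H\"older's inequality gives
\begin{equation}\label{eq:Fder}
|\partial_I^3F|\le Ce^{-\tilde Z/2}\sum_x\pi(x)(\gamma w_I)^3,\qquad |\partial_I^4F|\le Ce^{-\tilde Z/2}Y_I .
\end{equation}
For points of depth at most $\Delta_j$, (R1) and the table of parameters give
$$
\gamma B_jw_I\le C\gamma B_j(\Delta_j/\sqrt d)^{p/2}\le d^{-0.04}.
$$
By Step 1, such points persist, and remain distinct, as entry $I$ changes by up to $2B_j$. Meanwhile $\pi(x)$ and $w_I(x)$ change by bounded factors. Hence, if $|E_I|\le B_j$, the values of $\tilde Z$ at any two points of the segment $A_I\in[-B_j,B_j]$ agree up to constant factors and additive errors $e^{-d^c}$. The same is true of $Y_I$. Therefore
\begin{equation}\label{eq:fourth}
\sum_{I:|E_I|\le B_j}\ \sup_{|A_I|\le B_j}|\partial_I^4F|\le Ce^{-c\tilde Z(\sE)}\sum_IY_I(\sE)+d^pe^{-d^c}\le d^{-1+C\eps},
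\end{equation}
where the other entries are those of $\sE$ and the last step uses \eqref{eq:w4}.

\emph{Step 3: Taylor expansion.} Let $\sE^{I,t}$ be $\sE$ with entry $I$ set to $t$, and let $\kappa_0=\nu([-d^{0.1},d^{0.1}])\ge1/2$. Since $\sE^{I,t}$ is independent of $E_I$,
$$
\frac{\partial}{\partial\mu}\EE F(\sE)=\frac1{\kappa_0}\,\EE\sum_{I:|E_I|\le d^{0.1}}\int F(\sE^{I,t})\,(\nu_j-\nu_{j-1})(dt).
$$
We may restrict to the overwhelming events above, because $F$ is bounded. The signed measure $\nu_j-\nu_{j-1}$ annihilates quadratic polynomials and has bounded fourth absolute moment. Outside $[-B_j,B_j]$ it consists only of negligible normal tails.

Expand around $t=E_I$ to third order. By \eqref{eq:fourth}, the remainders sum to at most $d^{-0.6+C\eps}$. What is left is a bounded multiple of
$$
\sum_{I:|E_I|\le d^{0.1}}\partial_I^3F(\sE).
$$
If $p\ge4$, then \eqref{eq:w4}, \eqref{eq:Fder} and H\"older's inequality bound this by $d^{(3-p)/2+C\eps}$, and we are done.

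If $p=3$, Lemma \ref{le:crude}(b) shows that at most $Cd^{2.4}$ indices are omitted from the sum. By the same inequalities they contribute at most $d^{-0.15+C\eps}$. It remains to bound the full sum $\sum_I\partial_I^3F$.

\emph{Step 4: cancellation for $p=3$.} By the chain rule, $\partial_I^3F$ is a linear combination, over triples $x,x',x''$ of top points, of
\begin{equation}\label{eq:three}
\gamma^3h_x'h_{x'}'h_{x''}',\qquad \gamma^2h_x'h_{x'}'',\qquad \gamma h_x''' .
\end{equation}
The coefficients do not depend on $I$, and their absolute values have a bounded sum. Extend $R$ by zero to $\RR^{3d}$. Let $e_I=\sum_k\be_{(k,i_k)}\prod_{l\ne k}x_{li_l}$ and $v=Re_I$. Implicit differentiation gives $h'=x^I$, $h''=e_I^\top Re_I$, and
$$
h'''=6\,(x_{1i_1}v_{2i_2}v_{3i_3}+v_{1i_1}x_{2i_2}v_{3i_3}+v_{1i_1}v_{2i_2}x_{3i_3})-3x^I|v|^2+\nabla^3f(0)[v,v,v].
$$
Regard $I$ as uniformly random, so that $i_1,i_2,i_3$ are independent. By \eqref{eq:l4}, each $x_{ki_k}$ has $L^4$ norm at most $d^{-1/2+C\eps}$. We must show that each quantity in \eqref{eq:three} has mean $O(d^{-3-c})$. Since $|v|\le C|e_I|/\sqrt d$, the last two terms of $h'''$ contribute at most $d^{-3.5+C\eps}$.

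The other terms expand into boundedly many monomials. Each is $\gamma^{3-n}$ times a product of $n$ entries of $R$ and $9-2n$ coordinates of top points, for some $n\in\{0,1,2\}$. At most three of these coordinates belong to any one mode, so their product has $L^{4/3}$ norm at most $d^{-(9-2n)/2+C\eps}$. The bound $C/\sqrt d$ on entries of $R$ thus gives $d^{-3+C\eps}$, and we need a further gain.

Suppose first that the monomial contains an entry $R_{(k,i_k),(l,i_l)}$ with $k\ne l$. Since $\|R\|_{\rm HS}\le C$, this entry has $L^2$ norm at most $C/d$, and hence $L^4$ norm at most $Cd^{-3/4}$. H\"older's inequality gains a factor $d^{-1/4}$.

Otherwise all entries of $R$ are diagonal, and the mean factorizes over the three modes. As $n\le2$, some mode $k$ carries no entry of $R$. The formulas above show that this mode carries exactly three coordinates. Its factor is therefore of the form $d^{-1}\sum_ix_{ki}x'_{ki}x''_{ki}$, and (R4) gains a factor $d^{-0.1}$.

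Hence $|\sum_I\partial_I^3F|\le d^{-0.1+C\eps}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Clearly (iii) implies (ii). If (i) fails, then along a subsequence $d^p\PP(|E|>2a_p\sqrt d)$ is bounded away from zero. Since $\|\sE\|\ge\max_I|E_I|$, (ii) fails as well.

Now assume (i), and let the entries of $\sE$ have law $\nu_0$. For the Gaussian tensor, \eqref{eq:KR} and \eqref{eq:incr} show that the critical points with values below $u(s)$ contribute $O(\sqrt d/\gamma)=o(1)$ to $\EE Z$. On the other hand, for any fixed $\delta>0$, $Z\to\infty$ when the norm exceeds $u(s+\delta)$. By Theorem \ref{th:gauss}, $\EE F(\sG)\to\exp(-e^{-s})$. Proposition \ref{pr:fine} then gives
\begin{equation}\label{eq:limit}
\EE\exp\{-Z_{\gamma,s}(\sE)\}\to\exp(-e^{-s})
\end{equation}
for every $s$ and both values of $\gamma$. Since $Z\to\infty$ on $\{\|\sE\|>u(s+\delta)\}$, we obtain
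$$
\liminf_{d\to\infty}\PP\{\|\sE\|\le u(s+\delta)\}\ge\exp(-e^{-s}).
$$

For the reverse bound, let $\gamma_1=d^{1/2+\eps/2}$ and $\gamma_2=d^{1/2+\eps}$. By \eqref{eq:limit}, there is $s'$ such that $Z_{\gamma_1,s'}\le1$ with probability at least $1-\delta$. If in addition $\|\sE\|\le u(s-\delta)$, then a termwise comparison gives
$$
Z_{\gamma_2,s}\le\exp\Big\{\frac{\gamma_1(s'-s)-(\gamma_2-\gamma_1)\delta}{\theta_p\sqrt d}\Big\}\to0 .
$$
By \eqref{eq:limit} again,
$$
\limsup_{d\to\infty}\PP\{\|\sE\|\le u(s-\delta)\}\le\exp(-e^{-s})+\delta .
$$
As $s$ and $\delta$ are arbitrary, (iii) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:test}]
The level follows from Theorem \ref{th:main}. For the power, note that $\|\sX\|\ge\lambda+\sE(\bu_1,\dots,\bu_p)$, and that the last term has mean zero and variance one.
\end{proof}

\appendix
\section{Proof of Lemma \ref{le:crude}}

We use Corollary 1.4 of \cite{B24}. It states that if $\sA$ has independent mean zero entries, bounded by $K$ and with variances at most $\sigma^2$, then
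$$
\EE\|\sA\|\le C(\sigma\sqrt d+K\log^2d),\qquad \PP(\|\sA\|\ge\EE\|\sA\|+t)\le Ce^{-ct^2/K^2},
$$
with constants depending only on $p$.

(a) Only normal tails lie beyond $\eta\sqrt d$, which gives the bound on the entries. Each slice contains on average $O(d^{-1/2})$ entries larger than $B_2$. With overwhelming probability, therefore, no slice contains more than $\eta^{-1/2}$ of them. Since $|x^I|\le(x_{1i_1}^2+x_{2i_2}^2)/2$, we get $\|\sE^{>B_2}\|\le\eta^{1/2}\sqrt d$.

For $T\ge d^{1/4}$, we have $\|\EE\sE^{>T}\|\le Cd^{p/2}T^{1-2p}\le Cd^{1/4}$. Now apply the cited result, with $K=2B_2$, to the centered parts of $\sE$ and of $\sE^{>T}$ below $B_2$. This gives $\|\sE\|\le C\sqrt d$. It also gives $\|\sE^{>T}-\EE\sE^{>T}\|=o(\sqrt d)$ for $T=\log d$ and for $T=d^{1/4}$, since the variances then tend to zero.

(b) By \eqref{eq:law} and the Chernoff bound, with overwhelming probability the number of entries larger than $2^n$ is at most $Cd^p\max(2^n,B)^{-2p}+\log^2d$ for all $n$ with $d^{0.1}/2\le2^n\le\sqrt d$. The same holds in every slice, with $d^{p-1}$ in place of $d^p$. Multiply by $2^{n+1}$ and sum over $2^n>T/2$.

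(c) By the proof of (a), we may replace $\sE$ by its centered part below $\log d$. For fixed unit vectors, $|\sE(y)|$ has expectation at most $1$, and the length of a contraction has expectation at most $\sqrt d$. Both are convex $1$-Lipschitz functions of the entries. By Talagrand's inequality, either exceeds its expectation by $d^{(1-\eps)/2}$ with probability at most $C\exp(-cd^{1-\eps}/\log^2d)$. The tuples $y$ in question have a $(1/d)$-net of size $\exp(Cd^{1-2\eps}\log d)$. A union bound, together with $\|\sE\|\le C\sqrt d$, finishes the proof. \qed

\end{document}
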